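\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\mc}{\mathcal}
\newcommand{\kk}{\Bbbk}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}

\title{Entire curves in general hypersurfaces lie in rational curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

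\begin{abstract}
This paper determines the entire curves in a Zariski general hypersurface $X\subset\PP^n$ of degree $d\geq n+Cn^{2/3}(\log n)^2$, where $C$ is an absolute constant. We show that every non-constant holomorphic map $\CC\to X$ takes its values in a rational normal curve contained in $X$, of degree at most $(n-4)/(d-n-1)$. The bound on the degree of the curve is sharp, and the bound on $d$ is asymptotically sharp.

Thus no entire curve in $X$ has Zariski closure of dimension greater than one, and the exceptional set in the Green--Griffiths--Lang conjecture is identified exactly. The proof combines jet differentials of small multiplicity, slopes of vector bundles along an entire curve, and a form of Tsen's theorem with growth estimates.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth hypersurface of degree $d$ in complex projective space $\PP^n$, and call a non-constant holomorphic map $\CC\to X$ an entire curve. When $d\geq n+2$ the variety $X$ is of general type, and the conjecture of Green, Griffiths and Lang \cite{GG,Lang} predicts that its entire curves all lie in one proper algebraic subset. The conjecture does not say what these curves are. Our purpose is to list them when $X$ is general and $d\geq(1+o(1))n$.

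More precisely, a count of parameters leads one to expect rational curves of degree $e$ on $X$ exactly when $e(d-n-1)\leq n-4$. We prove that, once $d\geq n+Cn^{2/3}(\log n)^2$, these curves account for all entire curves. They move in families whose dimension can be close to $n$, and they meet one another. So it is not enough to confine an entire curve to the locus which they sweep out. One must also show that it cannot travel across this locus.

Entire curves in generic hypersurfaces were the original motivation for the geometric invariant theory of graded unipotent groups developed by B\'erczi, Doran, Hawes and Kirwan \cite{BDHK}. Siu \cite{Siu} and Brotbek \cite{Brotbek} proved hyperbolicity in sufficiently large degree, and Diverio, Merker and Rousseau \cite{DMR} gave the first effective bound for algebraic degeneracy in all dimensions. By applying the theory of \cite{BDHK} to reparametrisations of jets, B\'erczi and Kirwan \cite{BK} obtained bounds of order $n^4$; Cadorel \cite{Cadorel} later found another route to polynomial bounds.

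Recently Guo, Hou and Xie \cite{GHX} have shown that, for large $n$, almost every hypersurface of degree $d\geq 2n-2$, in the sense of Lebesgue measure, is hyperbolic. They have also treated arbitrary surfaces of general type \cite{GHX2}. In \cite[\S1.8]{GHX} they ask whether hyperbolicity in degree $2n-2$ holds on a Zariski open set, and whether entire curves are algebraically degenerate for almost every equation when $n+2\leq d\leq 2n-3$. For large $n$ our classification answers the first question, and it answers the second for all but $O(n^{2/3}(\log n)^2)$ of the degrees concerned.

The proof has two parts. In the first we regard an entire curve as a point of $X$ over the field of meromorphic functions. We show that this point lies on a curve $\Sigma\subset X$ of small degree whose coefficients grow much more slowly than the point does. As in Siu's method we differentiate jet differentials in the direction of the equation of $X$, but we measure the cost by Harder--Narasimhan slopes along the entire curve instead of by pole orders of vector fields. In the second part we show that a non-constant $\Sigma$ would carry another point, growing only about as fast as $\Sigma$ itself, which contradicts the first part. No quotient by the reparametrisation group is taken. We use only its grading one-parameter subgroup, which contracts every jet to a constant jet.

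Several ingredients adapt earlier ideas. Degrees along an entire curve, and the use of the logarithmic derivative lemma in Lemma \ref{lem:jets}, come from McQuillan \cite{McQ}; heights of the same kind appear in \cite{GHX}. The probabilistic count of jet differentials is modelled on Demailly \cite{Dem}, and the use of Schur bundles on Merker \cite{Merker}. Positivity of the bundle of forms vanishing at a point underlies the work of Clemens, Ein and Voisin \cite{Clemens,Ein,Voisin} on algebraic subvarieties. Adding variables to the equation is in the spirit of Clemens--Ran \cite{CR} and Riedl--Yang \cite{RY}.

The paper is arranged as follows. The results are stated in \S\ref{sec:results}. Slopes are set up in \S\ref{sec:slopes} and jet differentials are constructed in \S\ref{sec:jets}; the two are combined into an inequality in \S\ref{sec:enlarge}. This inequality is applied in \S\ref{sec:small} to entire curves satisfying many algebraic equations, and in \S\ref{sec:curve} to construct $\Sigma$. Points of slow growth on $\Sigma$ are found in \S\ref{sec:tsen}, and the proof is completed in \S\ref{sec:end}.

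\section{Statement of results}\label{sec:results}

\subsection{The classification}
A property holds for a \emph{general} hypersurface if it holds on a non-empty Zariski open set of equations. \emph{Very general} means outside a countable union of proper closed subsets. Lines and smooth conics count as rational normal curves.

\begin{thm}[Classification of entire curves]\label{thm:main}
There is an absolute constant $C$ with the following property. Let $n\geq3$ and $d\geq n+Cn^{2/3}(\log n)^2$, and let $X\subset\PP^n$ be a general hypersurface of degree $d$. Then the image of every entire curve in $X$ lies in a rational normal curve contained in $X$, whose degree $e$ satisfies
\[ e\leq \frac{n-4}{d-n-1}. \]
\end{thm}

\begin{cor}\label{cor:main}
Let $X$ be as in Theorem \ref{thm:main}. Then

\noindent (i) the union of the entire curves in $X$ is the union of these rational curves, and it is not Zariski dense;

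\noindent (ii) every non-constant holomorphic map $\CC^m\to X$ has image in one of these curves;

\noindent (iii) the variety of lines on $X$ is Kobayashi hyperbolic;

\noindent (iv) $X$ is Kobayashi hyperbolic if $d\geq 2n-2$.
\end{cor}

\begin{rmk}
Smooth rational curves of each permitted degree do exist on $X$ \cite{Fur}. So as $d$ decreases, the first entire curves to appear are lines, at $d=2n-3$. Conics follow when $d\leq(3n-2)/2$, then twisted cubics when $d\leq(4n-1)/3$, and so on. The leading term $n$ in the bound on $d$ cannot be lowered, since $X$ is covered by rational curves when $d\leq n$. We prove nothing about the remaining degrees $n+2\leq d<n+Cn^{2/3}(\log n)^2$, and we have not computed $C$.
\end{rmk}

\subsection{The two main steps}
Let $S=\bigoplus S_j=\CC[x_0,\dots,x_n]$ and $X=\{F=0\}$. Throughout we put
\[ \delta=d-n-1,\qquad \mu=d^{-1/3}(\log d)^{3/2},\qquad \nu=1000\mu,\qquad d_0=\lceil\mu d\rceil . \]
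The symbols $O$ and $o$ refer to $d\to\infty$, uniformly in $n$, unless a radius is the variable. By enlarging $C$ we may assume that $d$ exceeds any given absolute constant and that $\delta\geq d^{2/3}(\log d)^2$. In particular
\[ \mu d=o(\delta),\qquad 1/\mu=o(d^{1/3}). \]

Let $\mc M$ be the field of meromorphic functions on $\CC$. A holomorphic map $f:\CC\to\PP^n$ is the same as a point of $\PP^n(\mc M)$. Its Nevanlinna characteristic is written $T_f(\varrho)$, and $f$ is \emph{transcendental} if it is not given by rational functions, so that $\log\varrho=o(T_f(\varrho))$. For a curve $\Sigma\subset\PP^n_{\mc M}$ let $T_\Sigma$ be the characteristic of its Chow point. Fix an ultrafilter on $[1,\infty)$ containing the complement of every set of finite measure. All limits in $\varrho$ are taken along it.

\begin{defn}
A \emph{small curve} over an extension field of $\CC$ is a geometrically integral curve in $X$, defined over that field, of degree at most $d^{1/3}$.
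\end{defn}

\begin{thm}[A slowly moving small curve]\label{thm:structure}
Let $X$ be as in Theorem \ref{thm:main} and let $f\in X(\mc M)$ be transcendental. Then $f$ lies on a small curve $\Sigma$ over $\mc M$ with $\lim T_\Sigma/T_f\leq1/d$.
\end{thm}

\begin{thm}[Points of slow growth]\label{thm:tsen}
Let $\Sigma\subset\PP^n_{\mc M}$ be a rational normal curve isomorphic to $\PP^1_{\mc M}$. Then every non-empty Zariski open subset of $\Sigma$ contains an $\mc M$-point $g$ such that
\[ T_g(\varrho)\leq 6\,T_\Sigma(\varrho)+O(\log\varrho) \]
for $\varrho$ outside a set of finite measure.
\end{thm}

We will use generic smoothness in the following form. Given finitely many morphisms from schemes of finite type over $\CC$ to $S_d$, their differentials are surjective at every point over a general $F$.

\section{Slopes along an entire curve}\label{sec:slopes}

\subsection{Models}
Fix a transcendental $f:\CC\to\PP^n$. Let $\mc K\subset\mc M$ be the field generated over $\CC$ by the ratios of the coordinates of $f$ and all their derivatives. By the logarithmic derivative lemma \cite{NW}, every $\psi\in\mc K^*$ satisfies $T_\psi=O(T_f)$ and $m(\varrho,\psi'/\psi)=o(T_f)$ outside a set of finite measure.

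A \emph{model} is a smooth projective variety $Z$ with an inclusion $\CC(Z)\subset\mc K$, such that $f$ comes from a morphism $p:Z\to\PP^n$. A model is \emph{higher} than another if it dominates it compatibly with these inclusions; any two models have a common higher one. Each model carries a Zariski dense curve $f_Z:\CC\to Z$, and for a line bundle $\mc L$ on $Z$ we put
\[ \deg\mc L=\lim T_{f_Z,\mc L}/T_f . \]
This number depends only on the numerical class of $\mc L$ and is unchanged by pull-back to higher models. By the first main theorem it is non-negative on effective divisors, so it is given by a movable curve class. The bundle $L=p^*\OO(1)$ has degree $1$. The degree of a coherent sheaf is that of its determinant, and the slope is the degree divided by the rank.

A proper closed subset of $Z$ is \emph{null} if its divisorial components have degree zero. Ranks and degrees are not affected by changes along null sets, so we will only require sheaves, maps and exact sequences to be given off a null set.

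\begin{lem}\label{lem:jets}
Let $g:\CC\to W$ be a holomorphic map to a smooth projective variety, with coordinates in $\mc K$, and let $k\geq0$. On every sufficiently high model $Z$, the $k$-jet of $g$ comes from a morphism to the jet space $J_kW$ defined off a null set.
\end{lem}

\begin{proof}
Let $\psi\in\mc K$ be non-constant. Choose $Z$ so that $\psi:Z\to\PP^1$ is a morphism and $\psi'$ defines a rational section of $\psi^*T_{\PP^1}$ whose zero divisor is disjoint from its polar divisor $\Delta$. This section is holomorphic along $f_Z$, so $f_Z$ misses $\Delta$. Its norm is $|\psi'|/(1+|\psi|^2)\leq|\psi'/\psi|$, so the proximity function of $\Delta$ is at most $m(\varrho,\psi'/\psi)+O(1)$. Hence $\deg\Delta=0$, and off $\Delta$ the function $\psi'$ is regular wherever $\psi$ is. This persists on higher models. Now apply it to the ratios of the coordinates of $g$ and their derivatives of order less than $k$.
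\end{proof}

For a coherent sheaf $\mc E$ write $\mc E\geq s$ if every torsion-free quotient $\mc Q$ has $\deg\mc Q\geq s\rk\mc Q$. This property passes to quotients and extensions, and from a subsheaf of full rank to the whole sheaf. We need two facts about movable classes from \cite[\S2 and \S4]{GKP}. First, Harder--Narasimhan filtrations exist. Thus a torsion-free $\mc E$ has a largest subsheaf $\mc E^{\geq s}$ which is $\geq s$; it is saturated, and the non-zero subsheaves of $\mc E/\mc E^{\geq s}$ have slope less than $s$. Second, if $\mc E\geq s$ and $\mc E'\geq s'$ then $\mc E\otimes\mc E'\geq s+s'$.

Subsheaves of trivial bundles have degree at most $0$. We write
\[ M_j=\ker(S_j\otimes\OO_Z\to L^j). \]
This bundle has degree $-j$, and $M_j\geq-1$ because $M_j\otimes L$ is globally generated.

\begin{lem}\label{lem:HN}
Let $\mc E$ be a vector bundle on a model. On some higher model its Harder--Narasimhan filtration consists of subbundles and pulls back to the Harder--Narasimhan filtration on all still higher models.
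\end{lem}

\begin{proof}
Each $\mc K$-subspace of the generic fibre becomes a subbundle on a suitable model, and this can only raise its degree. Let $s<\infty$ be the supremum of the slopes of such subbundles, and let $a$ be the largest rank in which the slopes approach $s$. Choose $\epsilon>0$ so that all subbundles of larger rank have slope at most $s-\epsilon$. Two distinct subbundles of rank $a$ and slope greater than $s-\epsilon/2$ would generate one of larger rank and slope greater than $s-\epsilon$, since their intersection has slope at most $s$. So there is only one. It has slope $s$ and is semistable on every higher model. Now pass to the quotient and use induction on the rank.
\end{proof}

\subsection{Surjections with controlled kernel}

\begin{defn}
Let $\sigma\geq0$. A map of sheaves is a \emph{$\sigma$-surjection} if it is surjective off a null set and its kernel is $\geq-\sigma$.
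\end{defn}

The snake lemma gives three rules.

\noindent (R1) A composite of $\sigma$-surjections is a $\sigma$-surjection.

\noindent (R2) If a composite $\mc E'\to\mc E\to\mc F$ is a $\sigma$-surjection and $\mc E\geq-\sigma$, then $\mc E\to\mc F$ is a $\sigma$-surjection.

\noindent (R3) A map of finitely filtered sheaves is a $\sigma$-surjection if all its graded pieces are.

\begin{lem}\label{lem:open}
If one member of an irreducible algebraic family of maps between two vector bundles on $Z$ is a $\sigma$-surjection, then so is the very general member.
\end{lem}

\begin{proof}
We may clear poles by twisting with a null divisor, and assume that all members are generically surjective. The cokernels of the dual maps then form a flat family. A member is a $\sigma$-surjection if and only if every subsheaf $\mc Q$ of this cokernel, torsion or not, has $\deg\mc Q\leq\sigma\rk\mc Q$. So the locus where this fails is the union of the images of countably many components of the relative Quot scheme, and these images are closed.
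\end{proof}

Suppose that $L$ is the pull-back of $\OO(1)$ under a given morphism $Z\to\PP^m$. Except in \S\ref{sec:small} this morphism will be $p$.

\begin{defn}
A map $\mc E\to L^{d'}$ is \emph{$(b,c,\sigma)$-completable} if there are forms $a_1,\dots,a_c$ of degree $d'-b$ on $\PP^m$ for which the resulting map $\mc E\oplus(L^b)^{\oplus c}\to L^{d'}$ is a $\sigma$-surjection.
\end{defn}

When $\mc E$ is a vector bundle, Lemma \ref{lem:open} shows that very general forms will then do.

\begin{lem}\label{lem:complete}
Let $\mc G\geq-\sigma$, let $\varphi:\mc G\to L^{j}$ be non-zero, and suppose that $j\leq bc\leq d'$. Then $\mc G\otimes L^{d'-j}\to L^{d'}$ is $(b,c,\sigma)$-completable.
\end{lem}

\begin{proof}
Let $x,y$ be general linear forms. The $c$ monomials of degree $c-1$ in $x^b,y^b$ define a map $(L^b)^{\oplus c}\to L^{bc}$ which in codimension one is surjective with trivial kernel. The map
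\[ (\varphi,x^{d'-bc}):(\mc G\otimes L^{d'-j})\oplus L^{bc}\to L^{d'} \]
is also surjective in codimension one, and its kernel contains an image of $\mc G\otimes L^{bc-j}$ of full rank. Now use (R1).
\end{proof}

\subsection{Forms vanishing to a prescribed order}
Regard $P\in S_j\otimes\mc K$ as a form $P_\zeta$ depending on $\zeta\in\CC$, and work in affine coordinates. We say that $P$ \emph{vanishes to order $i$} along $f$ if $P_\zeta(f(\zeta+\tau))=O(\tau^i)$ identically in $\zeta$. On a high model such forms make up a subbundle $E_i$ of $S_j\otimes\OO_Z$. By Lemma \ref{lem:jets} the coefficient of $\tau^i$ defines a map $E_i\to L^j$ with kernel $E_{i+1}$, which we call the \emph{leading coefficient}.

\begin{lem}\label{lem:G}
Let $U\subset S_j$ be a subspace of dimension greater than $k$ which contains no non-zero form vanishing on $f(\CC)$, and let $\sigma\geq kj/(\dim U-k)$. On every sufficiently high model there are subbundles $G_0,\dots,G_k$ of $U\otimes\OO_Z$ such that $G_i\geq-\sigma$, the forms in $G_i$ vanish to order $i$ along $f$, and the leading coefficient $G_i\to L^j$ is non-zero.
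\end{lem}

\begin{proof}
Replace $E_i$ by its intersection with $U\otimes\OO_Z$, so that $E_i=0$ for large $i$. Take a model on which Lemma \ref{lem:HN} holds for all the $E_i$, and put $G_i=E_i^{\geq-\sigma}$. Since $\rk E_k\geq\dim U-k$ and $\deg E_k\geq-kj$, we have $G_k\neq0$. If $G_i\subset E_{i+1}$ then $G_{i+1}=G_i$. So the leading coefficient is non-zero on $G_i$ for some $i\geq k$.

It remains to descend from $i$ to $i-1$. Let $P'$ be obtained by differentiating the coefficients of $P$. Then $P'_\zeta(f(\zeta+\tau))=(\partial_\zeta-\partial_\tau)P_\zeta(f(\zeta+\tau))$. Hence $P\in E_i$ implies $P'\in E_{i-1}$, and the leading coefficient is multiplied by $-i$. The induced linear map $G_i\to(U\otimes\OO_Z)/G_i$ is the $1$-jet of a curve in a Grassmannian, so it is regular off a null set by Lemma \ref{lem:jets}. The sheaf generated by $G_i$ and its derivatives is therefore an extension of a quotient of $G_i$ by $G_i$. It is thus $\geq-\sigma$, and so lies in $G_{i-1}$.
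\end{proof}

\section{Jet differentials of small multiplicity}\label{sec:jets}

Let $W$ be a smooth projective variety of dimension $r$, with cotangent bundle $\Omega$ and canonical bundle $\omega$. The Green--Griffiths bundle $E_{k,m}$ consists of the functions on the fibres of $J_kW\to W$ which have weight $m$ for the rescaling $\tau\mapsto a\tau$. Locally it is spanned by monomials in variables $u_{s,i}$ of weight $s$, for $1\leq s\leq k$ and $1\leq i\leq r$. It has a filtration with graded pieces
\begin{equation}\label{eq:graded}
\Sym^{l_1}\Omega\otimes\dots\otimes\Sym^{l_k}\Omega,\qquad l_1+2l_2+\dots+kl_k=m
\end{equation}
(see \cite{GG,Dem}). Rescaling contracts every jet at $w$ to the constant jet $0_w$. So the multiplicity on $J_kW$ of a jet differential at any jet over $w$ is at most its multiplicity at $0_w$.

\begin{propn}\label{prop:jets}
There are absolute constants $C_1$ and $R_0$ with the following property. Let $A$ be very ample on $W$, let $0<\epsilon\leq1$, and let $R\geq\max(R_0,r,\epsilon^{-2})$ be an integer such that $(A^r)\leq R^r$ and both $A^R\otimes\omega^{\pm1}$ are nef. Put $k=R^{\lceil C_1/\epsilon\rceil}$. Then for every $w\in W$ there are integers $m\geq0$, $\theta>0$ and a section of
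\[ E_{k,m}\otimes\omega^{-\theta}\otimes A^{\lfloor\epsilon r\theta\rfloor} \]
whose multiplicity at $0_w$ is at most $5r\theta$.
\end{propn}

No positivity of $\omega$ is assumed here.

\begin{proof}
Write $\mc V(j)=\mc V\otimes A^j$, and let $S_\lambda$ be the Schur functor of a partition $\lambda=(\lambda_1\geq\dots\geq\lambda_r)$.

\smallskip\noindent\emph{Step 1: two estimates for cohomology.}
The bundle $\Omega(2)$ is globally generated. So $S_\lambda(\Omega(2))$ is the direct image of a nef line bundle on the flag bundle of $\Omega$, with no higher direct images. By Kodaira vanishing on the flag bundle there is $j_0$, depending only on $(W,A)$, such that
\begin{equation}\label{eq:vanish}
H^q(S_\lambda\Omega\otimes\mc N(j))=0\qquad\text{for $q>0$, $\mc N$ a nef line bundle, and } j\geq2|\lambda|+j_0 .
\end{equation}

Next let $\mc V$ be a bundle and $t$ a positive integer with $H^{>0}(\mc V(j))=0=H^{<r}(\mc V(-j))$ for all $j\geq t$. Then
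\begin{equation}\label{eq:crude}
h^q(\mc V)\leq 2^{r+1}\,(A^r)\,((r+2)t)^r\rk\mc V .
\end{equation}
Indeed, the Koszul complex of $r+1$ general sections of $A^t$ gives an acyclic resolution of $\mc V$, whence $h^q(\mc V)\leq2^{r+1}h^0(\mc V((r+1)t))$. The Koszul complex of $r$ general sections of $A^{(r+2)t}$ shows that sections of $\mc V((r+1)t)$ restrict injectively to their finite zero set.

\smallskip\noindent\emph{Step 2: random monomials.}
Let $H_k=\sum_{s\leq k}1/s$. If $R_0$ is large in terms of $C_1$ then $C_1\epsilon^{-1}\log R\leq H_k\leq R$. Choose a multiple $N$ of $kR^2$ with $N\geq j_0$, and put
\[ \theta=N\lfloor H_k-8\log R\rfloor\geq NH_k/2,\qquad \beta=\lfloor\epsilon r\theta\rfloor . \]
Give each monomial of weight $m$ a probability proportional to $\exp(-m/N)$. The exponent of $u_{s,i}$ is then distributed as $\lfloor NY_{s,i}/s\rfloor$, where the $Y_{s,i}$ are independent exponential variables of mean $1$. So the degree of the monomial is at most $NY$, where $Y=\sum Y_{s,i}/s$. We have
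\begin{equation}\label{eq:moments}
\mathbf E\,Y=rH_k,\qquad \mathbf E\exp(Y/2)\leq\exp(r(H_k+1)/2),\qquad \mathbf E(1+Y)^{2r}\leq(3R^3)^{2r},
\end{equation}
the last by Minkowski's inequality.

A \emph{diagonal} is a product $u_{s_1,1}\cdots u_{s_r,r}$ with $s_1<\dots<s_r$. Call a monomial \emph{good} if its degree is at most $rN(H_k+41\log R)$ and it is divisible by a product of $\theta$ diagonals, and \emph{bad} otherwise. We claim that
\begin{equation}\label{eq:bad}
\mathbf P(\text{bad})\leq2R^{-20r}.
\end{equation}
By \eqref{eq:moments} the degree condition fails with probability at most $R^{-20r}$.

For the other condition, cut the integers in $(R^7,k]$ into consecutive blocks $I_1,\dots,I_B$, each minimal subject to $\sum_{s\in I_a}1/s\geq1/R$, and discard the remainder. Then $B\leq R^2$. Independent non-negative variables $V_s$ satisfy
\[ \mathbf P\Big(\sum V_s\leq\mathbf E\sum V_s-v\Big)\leq\exp\Big(-v^2\Big/2\sum\mathbf EV_s^2\Big), \]
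as follows from $\exp(-y)\leq1-y+y^2/2$ for $y\geq0$. So, except with probability $R^3\exp(-R^3/4)\leq R^{-20r}$, we have $\sum_{s\in I_a}Y_{s,i}/s\geq R^{-1}-R^{-2}$ for all $a$ and $i$. In that case the exponents of the $u_{s,i}$ with $s\in I_a$ add up to at least $N(R^{-1}-2R^{-2})$, for each $a$ and $i$. For $0\leq a\leq B-r$ form diagonals by taking the $i$th factor from $I_{a+i}$. No factor is used twice, and the number of diagonals obtained is at least
\[ (B-r+1)N(R^{-1}-2R^{-2})\geq N(H_k-7\log R-7)\geq\theta . \]
This proves \eqref{eq:bad}.

\smallskip\noindent\emph{Step 3: counting sections.}
Let $\mc F_m=E_{k,m}\otimes\omega^{-\theta}(\beta)$. Decompose each bundle \eqref{eq:graded} into Schur bundles $S_\lambda\Omega$, where $|\lambda|=\sum l_s$. Call $\lambda$ good if $|\lambda|\leq rN(H_k+41\log R)$ and $\lambda_r\geq\theta$. A polynomial divisible by a product of $\theta$ maximal minors of $(u_{s,i})$ lies in the isotypic components with $\lambda_r\geq\theta$, and the diagonals are the initial terms of these minors for a suitable term order. So in each multidegree $(l_s)$ the total rank of the bad summands is at most the number of bad monomials.

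For $1\leq q\leq r$ consider $\mc V=S_\lambda\Omega\otimes\omega^{-\theta}(\beta-qN)$. If $\lambda$ is good then $\mc V=S_{\lambda'}\Omega(\beta-qN)$ with $|\lambda'|\leq50rN\log R$, while $\beta\geq C_1rN(\log R)/3$. Taking $C_1=400$, we get $H^q(\mc V)=0$ from \eqref{eq:vanish}.

For arbitrary $\lambda$ we have $(S_\lambda\Omega)^*=S_{\lambda''}\Omega\otimes\omega^{-\lambda_1}$ with $|\lambda''|\leq r|\lambda|$. By \eqref{eq:vanish} and Serre duality we may therefore apply \eqref{eq:crude} with
\[ t=3R|\lambda|+R(\theta+1)+\beta+j_0\leq4R^2(N+|\lambda|). \]
Adding up, we find that
\begin{equation}\label{eq:corank}
\sum_{q=1}^r\binom rq h^q(\mc F_m(-qN))\leq N^r\sum_{u\text{ bad of weight }m}\big(R^5(1+\deg u/N)\big)^r .
\end{equation}

Choose sections $v_1,\dots,v_r$ of $A$ which give local coordinates at $w$ and have finitely many common zeros. By the Koszul complex, the left side of \eqref{eq:corank} bounds the corank of
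\[ H^0(\mc F_m)\to\mc F_m\otimes\OO_{W,w}/(v_1^N,\dots,v_r^N). \]
Suppose that, for every $m$, all sections have multiplicity greater than $rN(2H_k+1)$ at $0_w$. Then this corank is at least $N^r$ times the number of monomials of weight $m$ and degree at most $2rNH_k$. Sum over $m$ with the weights $\exp(-m/N)$. Markov's inequality, Cauchy--Schwarz, \eqref{eq:moments} and \eqref{eq:bad} give
\[ \tfrac12\leq\mathbf P(\deg u\leq2rNH_k)\leq R^{5r}(3R^3)^r\sqrt2\,R^{-10r}, \]
which is false for large $R$. Since $rN(2H_k+1)\leq5r\theta$, the proposition follows.
\end{proof}

\section{Enlarging the hypersurface}\label{sec:enlarge}

Let $\FF=\FF(m,\rho)$ be the variety of pairs consisting of a point of $\PP^m$ and a $\rho$-plane through it. Let $L$ be the pull-back of $\OO_{\PP^m}(1)$, let $\Lambda$ be the tautological bundle of rank $\rho+1$, and put $L'=\det\Lambda^*$. The tangent bundle of $\FF$ is globally generated, and $\omega_\FF=L^{-\rho-1}\otimes L'^{-m}$.

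Fix integers $d'>b\geq1$ and $c\geq1$. Let $\hat\FF$ be the bundle of lines in $L^{-b}\oplus\OO^{\oplus c}$, with fibre coordinates $z_0,\dots,z_c$ and dual tautological bundle $\xi$. It compactifies the total space of $(L^b)^{\oplus c}$. We identify $\FF$ with the zero section, on which $\xi=L^b$. For a form $\Phi$ of degree $d'$ and forms $\mathbf a=(a_1,\dots,a_c)$ of degree $d'-b$ on $\PP^m$, put
\[ W_{\Phi,\mathbf a}=\{z_0\Phi+z_1a_1+\dots+z_ca_c=0\}\subset\hat\FF . \]
This hypersurface has dimension $r=\dim\FF+c-1$ and canonical bundle $\omega_\FF\otimes L^{d'}\otimes\xi^{-c}$. Call $\Phi$ \emph{admissible} if $W_{\Phi,\mathbf a}$ is smooth for general $\mathbf a$. By Bertini's theorem the equation of any smooth hypersurface is admissible, and so is every $\Phi$ when $c>m$.

\begin{propn}\label{prop:key}
Fix a very ample $A$ on $\hat\FF$ and numbers $\epsilon,R$ such that the smooth $W_{\Phi,\mathbf a}$ satisfy the hypotheses of Proposition \ref{prop:jets}, and let $k$ be as there. Then the admissible forms have a finite partition into smooth locally closed subvarieties, independent of $f$, with the following property.

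Let $\Phi$ lie in the stratum $\mc S$, and let $g:\CC\to\FF$ have coordinates in $\mc K$ and satisfy $\Phi(g)=0$. Let $Z$ be a model on which $g$ is a morphism and Lemma \ref{lem:jets} holds for $g$ and $k$, and assume that the two bundles called $L$ agree on $Z$. Suppose that for $0\leq i\leq k$ there is a vector bundle $\mc E_i$, mapping to the forms in $T_\Phi\mc S\otimes\OO_Z$ which vanish to order $i$ along $g$, whose leading coefficient $\mc E_i\to L^{d'}$ is $(b,c,\sigma)$-completable. Then
\[ \deg\omega_\FF+d'-bc\leq r(5\sigma+\epsilon\deg A), \]
where degrees are those of pull-backs to $Z$.
\end{propn}

\begin{proof}
Let $\mc S'$ be a smooth irreducible locally closed set of admissible forms, and let $(\Phi,\mathbf a)$ be very general with $\Phi\in\mc S'$. Multiplicity is upper semicontinuous, so finitely many of the sections in Proposition \ref{prop:jets} suffice for all points of $W_{\Phi,\mathbf a}$. Only countably many bundles can occur, so by generic base change these sections extend over a Zariski neighbourhood of $(\Phi,\mathbf a)$. By properness they suffice for all points of all fibres over a smaller neighbourhood. Take the projection of this neighbourhood to $\mc S'$ as a stratum, and continue by noetherian induction.

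Now let $\Phi\in\mc S$ and $g$ be given, and fix a very general $\mathbf a$. Let $\mc J$ be the union of the $J_kW_{\Psi,\mathbf a}$, for $\Psi$ in a neighbourhood of $\Phi$ in $\mc S$. It is smooth. The curve $g$ lies in the zero section and in $W_{\Phi,\mathbf a}$, and its $k$-jet defines a morphism $\gamma$ to $\mc J$ off a null subset of $Z$.

For a bundle $\mc V$ on $\FF$, let $J\mc V$ be the bundle whose fibre at $z$ consists of the sections of $\mc V$ along the jet $\gamma(z)$. It is filtered by order of vanishing, with $k+1$ graded pieces $g^*\mc V$. Linearising the equation shows that $\gamma^*T_{\mc J}$ is the kernel of
\[ (T_\Phi\mc S\otimes\OO_Z)\oplus JT_\FF\oplus(JL^b)^{\oplus c}\longrightarrow JL^{d'} . \]
The source is $\geq0$. By (R3) the map $\bigoplus_i\mc E_i\oplus(JL^b)^{\oplus c}\to JL^{d'}$ is a $\sigma$-surjection. Hence (R2) gives $\gamma^*T_{\mc J}\geq-\sigma$.

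By the choice of strata there is a section $P$ of $\mc L=\omega^{-\theta}\otimes A^{\lfloor\epsilon r\theta\rfloor}$ on $\mc J$ with multiplicity at most $5r\theta$ at some point $\gamma(z)$. Here $\omega$ is the relative canonical bundle, and we have used that multiplicity on $\mc J$ is at most multiplicity on a fibre. Let $l$ be the least multiplicity of $P$ on the image of $\gamma$. Its Taylor terms of order $l$ define a non-zero map $(\gamma^*T_{\mc J})^{\otimes l}\to\gamma^*\mc L$. Therefore $\deg\gamma^*\mc L\geq-l\sigma\geq-5r\theta\sigma$, and we divide by $\theta$.
\end{proof}

\section{When the Hilbert function is small}\label{sec:small}

From now on $f$ lies in $X$. Let $\Gamma$ be its Zariski closure, $I\subset S$ the ideal of $\Gamma$, and $h(j)=\dim S_j/I_j$. Put $k_*=d^{2\lceil C_1/\mu\rceil}$. Lemma \ref{lem:G} requires the Hilbert function to be large compared with the order of the jets. When it is not, we replace $F$ by an equation in few variables, for which jets of much lower order suffice.

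\begin{propn}\label{prop:dichotomy}
Let $F$ be general. Then either $h(d_0)\geq3dk_*$, or $\Gamma$ is a curve of geometric genus at most $1$ and degree at most $d^n$.
\end{propn}

\begin{proof}
Suppose that neither holds. Let $t$ be the least integer with $t\geq\log_2d$ and $h(t)<2^t$. Since $\lceil\log_2(3dk_*)\rceil\leq d_0$, we have $t=O(\mu^{-1}\log d)$. Thus
\begin{equation}\label{eq:t}
t^3\log d=o(d),\qquad 2^{t-1}\leq d\,h(t),
\end{equation}
the second by minimality.

\smallskip\noindent\emph{Step 1: quadratic growth.}
Let $\Gamma'$ be a component of the zero set of $I_d$ containing $\Gamma$. Its degree is at most $d^n$, and its Hilbert function agrees with $h$ up to degree $d$. By our assumption and Picard's theorem, $\dim\Gamma'\geq2$.

Expand the forms of degree $t$ at a smooth point of $\Gamma'$, using affine linear functions as local coordinates. Their lexicographically least exponents form a set $\mc A$ of $h(t)$ lattice points, not all collinear. For $jt\leq d$ the $j$-fold sumset of $\mc A$ has at most $h(jt)$ elements. As in Freiman's lemma, project $\mc A$ generically to a plane and triangulate, using all its points as vertices. There are at least $h(t)-2$ triangles, and the $j$-fold dilate of each has $\binom{j-1}2$ interior points from the sumset. Hence
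\begin{equation}\label{eq:growth}
h(j')\geq h(t)\,d^2/(128t^2)\qquad\text{for } j'\geq d/3 .
\end{equation}

\smallskip\noindent\emph{Step 2: eliminating variables.}
Let $y=(y_0,\dots,y_t)$ be general linear forms; they need not be independent. Green's restriction theorem \cite{Green} implies that if a graded quotient of $S$ has dimension less than $\binom{t+j}t$ in degree $t$, where $j\geq1$, then its quotient by a general linear form has dimension less than $\binom{t+j-1}t$ there. As $h(t)<\binom{2t}t$, we get $S_t\subset(y)+I$. So $y$ defines a morphism $\Gamma\to\PP^t$. Moreover, if $\mathfrak a$ is the ideal generated by $I_{\leq t}$, then $S/\mathfrak a$ is generated over $\CC[y]$ in degrees less than $t$.

We now use Kronecker's device of differentiating a generic relation. The same inequality $h(t)<\binom{2t}t$ gives a non-zero form $\Psi$ with $\Psi(y)\in I$; take it of least degree, which is at most $t$. Some partial derivative $D_0=(\partial_i\Psi)(y)$ is then not in $I$. Since $y$ is general, the relation deforms with $y$. Differentiating as $y_i$ moves in the direction of $x\in S_1$ gives $D_0x+\dot\Psi(y)\in I$. So $D_0S_1\subset\CC[y]+\mathfrak a$, and $D=D_0^t$ satisfies $DS\subset\CC[y]+\mathfrak a$. In particular
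\begin{equation}\label{eq:identity}
DF-\Phi(y)=\sum_\alpha B_\alpha P_\alpha,\qquad P_\alpha\in I_t,
\end{equation}
for a form $\Phi$ on $\PP^t$ of some degree $d'$ with $d\leq d'\leq d+t^2$. Here $\alpha$ runs over $\dim S_t$ indices. The curve $g=y(f)$ satisfies $\Phi(g)=0$.

\smallskip\noindent\emph{Step 3: deforming the new equation.}
We use Proposition \ref{prop:key} with
\[ \FF=\PP^t,\quad c=t\lceil\log d\rceil,\quad b=\lceil3d/5c\rceil,\quad A=\xi\otimes L^b,\quad \epsilon=1/100,\quad R=t^3 . \]
Since $c>t$, every form is admissible. We have $r\leq2c$ and $d'\leq2bc$, so $A^{2c}\otimes\omega^{\pm1}$ is nef and $(A^r)\leq2c\cdot2^{r+1}b^t\leq4c\cdot6^r$. The hypotheses therefore hold. The jet order $k$ is a fixed power of $t$, so $k\leq d\,h(t)$ by \eqref{eq:t}. Let $\mc S$ be the stratum containing $\Phi$.

Choose $h(t)$ points $v_j$ on the affine cone over $\Gamma$ such that forms of degree $t$ vanishing at all of them lie in $I$. Consider the variety of all tuples $(F,y,D,\Phi,(B_\alpha),(P_\alpha),(v_j))$ of the same sizes and degrees which satisfy $\Phi\in\mc S$, the identity in \eqref{eq:identity}, and $P_\alpha(v_j)=0$. For given $n$ and $d$ there are finitely many such varieties. As $F$ is general, the tangent space at our tuple maps onto $S_d$.

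Let $S^\flat\subset S_d$ be the image of the subspace where $\dot y=0$ and all $\dot v_j=0$. Its codimension is at most $(n+1)(t+1+h(t))\leq2d\,h(t)$. On this subspace $\dot P_\alpha(v_j)=0$, so $\dot P_\alpha\in I$. Differentiating \eqref{eq:identity} and reducing modulo $I$, we obtain a linear map
\[ S^\flat\to T_\Phi\mc S,\quad \dot F\mapsto\dot\Phi,\qquad\text{with}\quad\dot\Phi(y)\equiv D\dot F\pmod I . \]

\smallskip\noindent\emph{Step 4: the contradiction.}
Fix $x\in S_1\setminus I$. On any model, at most $n$ of the forms $\sum_i a^ix_i$, for $a\in\CC$, vanish along a given prime divisor. So the degrees of their greatest common divisors with $x$ add up to at most $n$. These degrees can only increase on higher models. Hence one of these forms, say $x'$, has a null set of common zeros with $x$ on every model.

Put $l=1000c$, $\kappa=\lceil d/2l\rceil$ and $d_1=d-\kappa l\in[d/3,d/2]$. Let $V$ be the space of binary forms of degree $l$, evaluated at $(x^\kappa,x'^\kappa)$. Off a null set, $V\otimes\OO_Z\to L^{\kappa l}$ is surjective with kernel $(L^{-\kappa})^{\oplus l}$. There is a subspace $U\subset S_{d_1}$ with $U\cap I=0$, $UV\subset S^\flat$ and, by \eqref{eq:t} and \eqref{eq:growth},
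\[ \dim U\geq h(d_1)-2(l+1)d\,h(t)\geq(l+1)d\,h(t)\geq(l+1)k . \]
Since $d_1/l\leq\kappa$, Lemma \ref{lem:G} gives bundles $G_i\geq-\kappa$ in $U\otimes\OO_Z$.

Map $\mc E_i=G_i\otimes V$ to $T_\Phi\mc S\otimes\OO_Z$ through $S^\flat$. Its image vanishes to order $i$ along $g$. Its leading coefficient is the $2\kappa$-surjection $\mc E_i\to G_i\otimes L^{\kappa l}$ followed by a twist of a map $G_i\to L^{d'-\kappa l}$, and the latter is non-zero because $D\notin I$. We have $d'-\kappa l\leq bc\leq0.7d$. So by Lemma \ref{lem:complete} and (R1) the leading coefficient is $(b,c,2\kappa)$-completable. Proposition \ref{prop:key} now gives
\[ d/4\leq-(t+1)+d'-bc\leq2c\,(10\kappa+2b/100)\leq d/20, \]
a contradiction.
\end{proof}

\section{A small curve through the entire curve}\label{sec:curve}

\subsection{An inequality for flags}
A subbundle $\Lambda^\perp\subset M_1$ of corank $\rho$ lifts $f$ to $\FF(n,\rho)$, with $\Lambda^*=(S_1\otimes\OO_Z)/\Lambda^\perp$. We will use the two choices $\Lambda^\perp=M_1$ and $\Lambda^\perp=M_1^{\geq-\nu}$. For the first, $\rho=0$ and $\deg\Lambda^*=1$. For the second, $-1\leq\deg(M_1/\Lambda^\perp)\leq-\rho\nu$, so $\rho\leq1/\nu$ and $\deg\Lambda^*\leq1$.

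\begin{propn}\label{prop:flags}
Let $F$ be general. There are a model $Z$ on which $M_1^{\geq-\nu}$ is a subbundle, and finitely many bundles $G_i\geq-\mu$ with non-zero maps $G_i\to L^{d_0}$, with the following property. Let $1\leq c\leq d$ and $\sigma\geq\mu$, and suppose that all the maps $G_i\otimes S_{d-d_0}\to L^d$ are $(1,c,\sigma)$-completable. Then for both choices of $\Lambda$
\begin{equation}\label{eq:flags}
d-1-\rho-n\deg\Lambda^*-c\leq8(\rho+2)d\,\sigma .
\end{equation}
\end{propn}

\begin{proof}
Take $\FF=\FF(n,\rho)$, $b=1$ and $\Phi=F$. Then $r\leq(\rho+2)d$, and the left side of \eqref{eq:flags} is the degree of the canonical bundle of $W=W_{F,\mathbf a}$. We treat the two cases of Proposition \ref{prop:dichotomy} in turn.

Suppose that $h(d_0)\geq3dk_*$. Put $A=\xi\otimes L\otimes L'$, $\epsilon=\mu$ and $R=d^2$. On a dense affine cell of $\hat\FF$ the embedding by $A$ is given by polynomials of degree at most $n+3$, so $(A^r)\leq d(n+3)^{r+1}\leq R^r$ on $W$. The other hypotheses of Proposition \ref{prop:jets} are clear, and $k=k_*$. A general $F$ lies in the open stratum for every $\rho$ and $c$, so $T_F\mc S=S_d$. Apply Lemma \ref{lem:G} to a complement of $I_{d_0}$ in $S_{d_0}$ to obtain the $G_i$, on a model high enough for the jets of both lifts. As $\deg A\leq3$, Proposition \ref{prop:key} gives \eqref{eq:flags}.

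Otherwise let $Z$ be the normalisation of $\Gamma$, and let $G_0$ be spanned by one form in $S_{d_0}\setminus I$. By (R2), for suitable general $\mathbf a$ the kernel $\mc T$ of $(S_d\otimes\OO_Z)\oplus T_\FF\oplus L^{\oplus c}\to L^d$ is $\geq-\sigma$. The lift $Z\to\FF$ has genus at most $1$ and degree bounded in terms of $n$ and $d$. By generic smoothness it deforms to first order, together with its source, in every direction in which $F$ moves. These deformations split the sequence
\[ 0\to T_W|_Z/T_Z\to\mc T/T_Z\to S_d\otimes\OO_Z\to0 . \]
Hence $T_W|_Z/T_Z\geq-\sigma$. Since $\deg T_Z\geq0$, the canonical bundle of $W$ has degree at most $r\sigma$.
\end{proof}

\subsection{Binary forms on a hyperplane section}
Fix $Z$ and the $G_i$ as in Proposition \ref{prop:flags}. Let $\kk_0\subset\CC$ be a countable algebraically closed field over which these data, $p$ and $F$ are defined. Let $y$ be a linear form over $\kk_0$ which is non-zero on $\Gamma$. Let $x$ be a linear form whose coefficients are algebraically independent over $\kk_0$, and let $\kk_1$ be the field they generate over $\kk_0$. Put $K_0=\kk_0(Z)$ and $K_1=\kk_1(Z)$.

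The divisor $H=\{x=0\}$ on $Z$ has degree $1$ and is prime over $\kk_1$. Its valuation on $K_1$ is trivial on $K_0$: it is the valuation of $x/y$, viewed as a linear polynomial over $K_0$ in the coefficients of $x$. Automorphisms of $\CC$ over $\kk_0$ preserve numerical classes on $Z$. So Harder--Narasimhan filtrations of sheaves defined over $\kk_0$ or $\kk_1$ are defined over the same field.

Let $B_j$ be the space of binary forms of degree $j$. For a linear form $z$, evaluation at $(y,z)$ gives a map
\[ \pi_j(z):B_j\otimes\OO_Z\to L^j|_H \]
which is surjective in codimension one. If it is a $\mu$-surjection then so is $\pi_{j+1}(z)$, by (R2). Put $J=\lceil6d/5\rceil$.

\begin{lem}\label{lem:curve}
Suppose that $\pi_J(z)$ is not a $\mu$-surjection for any linear form $z$ over $\kk_1$. Then the conclusion of Theorem \ref{thm:structure} holds.
\end{lem}

\begin{proof}
The prime divisors of $Z$ over $\kk_1$, weighted by their degrees, satisfy the product formula on $K_1$. We use the associated heights \cite[Chapter 1]{BG}. The height of a polynomial is the degree of the line bundle of which its coefficients are sections with no common divisor. It is additive by Gauss's lemma. For a point $q$ of projective space over $\overline K_1$, let $\hgt(q)$ be $[K_1(q):K_1]$ times its absolute Weil height. This is the height of the product of its conjugates, viewed as linear forms. For $\vartheta\in\overline K_1$ put $\hgt(\vartheta)=\hgt(1:\vartheta)$.

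Fix an extension $w$ of $\ord_H$ to $\overline K_1$. We have the Liouville inequality
\begin{equation}\label{eq:liouville}
\vartheta\neq0\ \text{ and }\ w(\vartheta)>0\quad\Longrightarrow\quad\hgt(\vartheta)\geq1,
\end{equation}
because the constant coefficient of the primitive minimal polynomial vanishes on $H$.

\smallskip\noindent\emph{Step 1: an equation for $z/y$ on $H$.}
For $j\leq J$ let $N_j=\ker\pi_j(z)$, which has degree $-1$. Let $\mc I_j=N_j^{\geq-\mu}$, and let $r_j$ be its corank. By hypothesis $r_j\geq1$, and
\[ -1+\mu r_j<\deg\mc I_j\leq0 . \]
So $r_j<1/\mu$. Also $\mc I_j$ is saturated in $B_j\otimes\OO_Z$ in codimension one, since otherwise its saturation would have degree $\deg\mc I_j+1>0$.

We have $B_1\mc I_j\subset\mc I_{j+1}$. Recall that a non-zero space $V$ of binary forms has $\dim B_1V\geq\dim V+1$, with equality only if $V$ consists of all multiples of one form in the given degree. So $r_j$ is non-increasing for $j\geq1/\mu$, and $r_j=r_{j+1}$ for some $j$ with $J-\lceil1/\mu\rceil\leq j<J$. For this $j$, generically $\mc I_j=P\cdot B_{j-r_j}$ for a binary form $P$ over $K_1$ of degree $r_j$. By Gauss's lemma $\deg\mc I_j$ is $-(j-r_j+1)$ times the height of $P$. Hence that height is at most $1/(J-2/\mu)\leq\eta$, where $\eta=0.9/d$. The primitive form $P$ vanishes at $(y,z)$ on $H$. So one of its roots $\vartheta_z$ satisfies
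\begin{equation}\label{eq:theta}
[K_1(\vartheta_z):K_1]\leq1/\mu,\qquad\hgt(\vartheta_z)\leq\eta,\qquad w(\vartheta_z-z/y)>0 .
\end{equation}

\smallskip\noindent\emph{Step 2: a point of small height.}
A $\kk_1$-linear combination of three elements obeying the first two bounds in \eqref{eq:theta} has $\hgt\leq3\eta/\mu^2<1$. By \eqref{eq:liouville}, $\vartheta_z$ is therefore determined by \eqref{eq:theta} and is $\kk_1$-linear in $z$, with $\vartheta_y=1$ and $\vartheta_x=0$. Define $q\in\PP^n(\overline K_1)$ by $z(q)=\vartheta_z$. For general $z$ the element $\vartheta_z$ generates $K_1(q)$ and has the same height as $q$. So $a=[K_1(q):K_1]\leq1/\mu$ and $\hgt(q)\leq\eta$. Moreover $x(q)=0$, and $q$ and $p$ have the same reduction at $w$.

\smallskip\noindent\emph{Step 3: the curve.}
Let $\mc I=M_d^{\geq-\mu/20}$. It is defined over $\kk_0$, contains $F$, and has corank at most $1+20d/\mu$ in $S_d\otimes\OO_Z$. We claim that it vanishes at $q$. If not, taking the norm to $K_1$ of the value at $q$ gives a non-zero homogeneous polynomial map of degree $a$ from $\mc I$ to $\OO_Z(d\Delta-H)$. Here $\Delta$ is the polar divisor of the product of the conjugates of $q$, which has degree $\hgt(q)$. The extra vanishing on $H$ occurs because forms in $M_d$ vanish at $p$. Polarising, we get
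\[ -1/20\leq-a\mu/20\leq d\eta-1=-1/10, \]
which is absurd.

Let $\Sigma$ be a component through $q$ of the zero set of $\mc I$ in $\PP^n$ over $\overline K_0$. It lies in $X$. The form $x$ vanishes at no $\overline K_0$-point, so $q$ is not such a point and $\dim\Sigma\geq1$. Now $\Sigma$ imposes at most $1+20d/\mu=o(d^{4/3})$ conditions on forms of degree $d$. A variety of dimension at least $2$ imposes at least $\binom{d+2}2$ conditions. A curve of degree $e$ imposes at least $\sum_{j=0}^d\min(j+1,e)$, as one sees by projecting to a plane. So $\Sigma$ is a curve of degree at most $d^{1/3}$.

The valuation $\ord_H$ extends uniquely to $\overline K_0K_1$. So any automorphism of $\overline K_0$ over $K_0$ extends to an automorphism of $\overline K_1$ over $K_1$ which preserves $w$. By the uniqueness in Step 2 this extension fixes $q$. It therefore preserves $\Sigma$, since distinct conjugates of $\Sigma$ meet only in $\overline K_0$-points. Thus $\Sigma$ is defined over $K_0\subset\mc M$. Reducing its equations at $w$ shows that it contains $p$, that is, the point $f$.

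Finally, the generic hyperplane section of $\Sigma$ is the single closed point $q$. Substituting $x$ into one argument of the Chow form of $\Sigma$ creates no common divisor of the coefficients, because the Chow form is irreducible and $x$ is generic. So the Chow form has height $\hgt(q)\leq\eta$, and $\lim T_\Sigma/T_f\leq\eta<1/d$.
\end{proof}

The exponent $J$ had to exceed $d$ in Step 3. The next lemma makes use of $\pi_J(z)$ nevertheless, by combining two spaces of binary forms of lower degree.

\begin{lem}\label{lem:pair}
Suppose that some $\pi_J(z)$ is a $\mu$-surjection, and put $l=\lfloor d/10\rfloor$. If $G$ is one of the $G_i$, then $G\otimes S_{d-d_0}\to L^d$ is $(1,d-l,2\mu)$-completable.
\end{lem}

\begin{proof}
Filter $L^d$ by the subsheaves $x^{2i}L^{d-2i}$ for $0\leq i\leq l$. The last of these receives a $0$-surjection from $d-2l$ copies of $L$, given by monomials in $x$ and $y$. By (R2) and (R3) it is enough to treat each of the other $l$ graded pieces using $G\otimes x^{2i}S_{d-d_0-2i}$ and one further copy of $L$.

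Fix $i<l$, and put $s=d-2i$ and $j=s-d_0$, so that $2j\geq J$. For $\varepsilon\in\CC$ let $\mc T_\varepsilon$ be the cokernel of
\[ L^{s-1}\oplus L^{s-2}\to L^s\oplus L^{s-1},\qquad(u,v)\mapsto(xu,\ xv-\varepsilon u). \]
Suppressing the map $G\to L^{d_0}$ and evaluation at $(y,z)$ from the notation, consider
\begin{equation}\label{eq:pair}
(G\otimes B_j)\oplus(G\otimes B_{j-1})\oplus L\to\mc T_\varepsilon,\qquad(\alpha,\beta,\gamma)\mapsto(\alpha+y^{s-1}\gamma,\ \beta+z^jy^{d_0-2}\gamma).
\end{equation}

Let $\varepsilon=0$, and work in codimension one. The map from $L$ has kernel $L(-H)\cong\OO_Z$. Its cokernel is identified with $L^{s+j}|_H$ by $(u,v)\mapsto y^{j+1}v-z^ju$. Since $B_{2j}=z^jB_j\oplus y^{j+1}B_{j-1}$, the first two summands map to this cokernel by
\[ G\otimes B_{2j}\to L^{d_0+2j}|_H . \]
This map is surjective, because $G\to L^{d_0}$ is defined over $\kk_0$ and so does not vanish along $H$. Its kernel contains $G\otimes\ker\pi_{2j}(z)$ with full rank. So \eqref{eq:pair} is a $2\mu$-surjection for $\varepsilon=0$.

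Adding $L^{s-1}\oplus L^{s-2}$ to the source turns \eqref{eq:pair} into a family of maps of vector bundles with the same kernels and cokernels. By Lemma \ref{lem:open} it is a $2\mu$-surjection for some $\varepsilon\neq0$. For this $\varepsilon$, the map $(u,v)\mapsto x^{2i}(\varepsilon u+xv)$ identifies $\mc T_\varepsilon$ with the $i$th graded piece of $L^d$. The form required is $x^{2i}(\varepsilon y^{s-1}+xz^jy^{d_0-2})$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:structure}}
Suppose that the conclusion fails. By Lemmas \ref{lem:curve} and \ref{lem:pair} we may apply \eqref{eq:flags} with $c=d-\lfloor d/10\rfloor$, $\sigma=2\mu$ and $\Lambda^\perp=M_1^{\geq-\nu}$. Since $\rho+2\leq2/\nu$, its right side is at most $32d/1000$. Hence $n\deg\Lambda^*\geq d/20$, and so $\deg\Lambda^*\geq1/20$.

The maximal destabilising subsheaf $\mc Y$ of $\Lambda^*$ therefore satisfies $\mc Y\geq\nu/40$. It maps non-trivially to $L$, because the kernel $M_1/\Lambda^\perp$ of $\Lambda^*\to L$ has only negative slopes. Put $a=\lceil40/\nu\rceil$ and $c=d_0+a$. For each $i$ the sheaf $\mc G=G_i\otimes\mc Y^{\otimes a}$ is $\geq1-\mu$ and maps non-trivially to $L^c$.

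Since $M_{d-c}\geq-1$, the map $\mc G\otimes S_{d-c}\to\mc G\otimes L^{d-c}$ is a $\mu$-surjection. By Lemma \ref{lem:complete} and (R1), $\mc G\otimes S_{d-c}\to L^d$ is $(1,c,\mu)$-completable. By (R2), so is $G_i\otimes\Sym^{d-d_0}\Lambda^*\to L^d$, through which it factors. The kernel of $G_i\otimes S_{d-d_0}\to G_i\otimes\Sym^{d-d_0}\Lambda^*$ is a quotient of a sum of copies of $G_i\otimes\Lambda^\perp$, so it is $\geq-2\nu$. Thus $G_i\otimes S_{d-d_0}\to L^d$ is $(1,c,2\nu)$-completable.

Now apply \eqref{eq:flags} again, this time with $\Lambda^\perp=M_1$. We obtain
\[ \delta\leq d_0+a+32\nu d=O(\mu d), \]
contradicting $\mu d=o(\delta)$. Only finitely many Zariski open conditions have been imposed on $F$, and none depends on $f$. \hfill$\Box$

\section{Points of slow growth on rational curves}\label{sec:tsen}

In this section we prove Theorem \ref{thm:tsen}, an analogue for entire families of the classical existence of sections of small degree on a ruled surface. The hypersurface $X$ plays no part.

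Let $e$ be the degree of $\Sigma$, and let $\phi$ denote an $(n+1)$-tuple of binary forms of degree $e$. Write $\Det\phi$ for the vector of minors of size $e+1$ of its coefficient matrix. Write $\Res\phi$ for the coefficient vector of the resultant of $x\circ\phi$ and $x'\circ\phi$, regarded as a polynomial in two linear forms $x,x'$. These vectors are $\SL_2$-invariant and homogeneous of degrees $e+1$ and $2e$. When $\phi$ parametrises a rational normal curve, $\Res\phi$ is its Chow form.

Suppose that $\phi$ has coefficients in the ring $\CC\{\zeta\}$ of convergent power series, and that $\Det\phi\neq0$. Call $\phi$ \emph{minimal} if $\ord\Res\phi$ is least among the tuples over $\CC\{\zeta\}$ obtained from it by scaling and by substitutions in $\GL_2$ over the fraction field.

\begin{lem}\label{lem:local}
(i) If $\phi$ is minimal then $2e\ord\Det\phi\geq(e+2)\ord\Res\phi$.

\noindent (ii) For a complex tuple $\phi$ let $|\phi|_0=\inf_{\gamma\in\SL_2(\CC)}\|\phi\circ\gamma\|$. There is a constant $C'$, depending only on $n$, $e$ and the norms, such that
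\[ |\phi|_0^{2e}\,\|\Det\phi\|^{2e}\leq C'\,\|\Res\phi\|^{e+2}. \]
\end{lem}

\begin{proof}
(i) The components of $\phi$ generate $\mc I(e)$ for an ideal $\mc I$ of finite colength on $\PP^1$ over $\CC\{\zeta\}$. Let $m_i$ be the multiplicities of its base points, including infinitely near ones. Then $\ord\Res\phi=\sum m_i^2$, this being the intersection number of two general members.

If a base point at $w_1=\zeta=0$ has multiplicity $m$, then $\zeta^{-m}\phi(w_0,\zeta w_1)$ is integral, and the order of its resultant differs from $\ord\Res\phi$ by $e^2-2em$. So minimality forces $m\leq e/2$. Multiplicities do not increase under blowing up, so all $m_i\leq e/2$.

The sheaf $\mc I(e)$ is globally generated and the fibres have dimension one, so $H^1(\mc I(e))=0$. The cokernel of the coefficient matrix of $\phi$ therefore surjects onto $\OO/\mc I$. By the Hoskin--Deligne formula \cite[Chapter 14]{HS}, the integral closure of $\mc I$ has colength $\sum m_i(m_i+1)/2$. Hence
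\[ \ord\Det\phi\geq\sum\frac{m_i(m_i+1)}2\geq\Big(\frac12+\frac1e\Big)\sum m_i^2 . \]

(ii) Let $P$ be an $\SL_2$-invariant polynomial, homogeneous of degree $j>0$. We claim that $|P|^{2e}\|\Det\|^{2ej}$ is bounded by a constant times $\|\Res\|^{(e+2)j}$. Both sides are invariant and homogeneous of degree $2e(e+2)j$. By the curve criterion for integral dependence \cite{LT}, it is enough to compare their orders along germs of curves, and we may assume that $\Det\neq0$ along the germ. The difference of the orders is unchanged on passing to a minimal tuple, where (i) applies. This proves the claim.

The infimum $|\phi|_0$ is attained in the orbit closure, at a zero of the moment map, and no non-zero such point lies in the null cone \cite{KN}. By compactness $|\phi|_0$ is therefore at most a constant times $\max|P(\phi)|^{1/\deg P}$, where $P$ runs over homogeneous generators of the invariants. This gives (ii).
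\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tsen}]
Parametrise $\Sigma$ by a tuple $\phi$ with entire coefficients. It is minimal outside a discrete subset of $\CC$. At the points of this subset choose local substitutions and scalings which make it minimal. They define a rank two bundle and a line bundle on $\CC$, both of which are trivial. So we may assume that $\phi$ is minimal everywhere.

Write $\langle\cdot\rangle$ for the mean over the circle of radius $\varrho$, and $N(\cdot)$ for the Nevanlinna counting function of the common zeros of a vector. By Jensen's formula
\[ \langle\log\|\Res\phi\|\rangle=T_\Sigma+N(\Res\phi)+O(1),\qquad\langle\log\|\Det\phi\|\rangle\geq N(\Det\phi)-O(1). \]
The two parts of Lemma \ref{lem:local} therefore give
\begin{equation}\label{eq:git}
\langle\log|\phi|_0\rangle\leq\frac{e+2}{2e}\,T_\Sigma+O(1)\leq\frac32\,T_\Sigma+O(1).
\end{equation}

Choose a form with entire coefficients which vanishes on the complement of the given open set but not on $\Sigma$. Choose $\zeta_0$ with $\Det\phi(\zeta_0)\neq0$, and $(\alpha_0,\beta_0)$, such that this form is non-zero at the point $\phi_{\zeta_0}(\beta_0,-\alpha_0)$ when $\zeta=\zeta_0$. The function
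\[ \psi(\zeta,w)=\frac6e\log\|\phi_\zeta(1,w)\| \]
is plurisubharmonic on $\CC^2$, and $|\alpha_0+\beta_0w|^2\exp(-\psi)$ is integrable on the line $\zeta=\zeta_0$. By the Ohsawa--Takegoshi theorem \cite{OT}, $\alpha_0+\beta_0w$ extends to a holomorphic function $s$ on $\CC^2$ with
\[ \int_\CC\frac{Q(\zeta)}{(1+|\zeta|^2)^2}\,dA(\zeta)<\infty,\qquad\text{where}\quad Q(\zeta)=\int_\CC|s(\zeta,w)|^2\exp(-\psi(\zeta,w))\,dA(w). \]
When $Q(\zeta)$ is finite, $|s|^2(1+|w|)^{-6}$ is integrable in $w$, so $s$ has degree at most one in $w$. Hence $s=\alpha(\zeta)+\beta(\zeta)w$ with $\alpha,\beta$ entire. Put $g=\phi(\beta,-\alpha)$. This is an $\mc M$-point of the given open subset of $\Sigma$.

Regard $s$ as a linear binary form. Up to constant factors we have $\|g\|\leq\|\phi\|\,\|s\|^e$ and $Q\geq\|s\|^2\|\phi\|^{-6/e}$, so $\|g\|\leq\|\phi\|^4Q^{e/2}$. Both $g(\zeta)$ and $Q(\zeta)$ are unchanged when $\SL_2(\CC)$ acts simultaneously on $\phi_\zeta$ and $s_\zeta$. For $Q$ this holds because the integrand is homogeneous of degree $-4$, and so defines a measure on $\PP^1$. It follows that $\|g\|$ is at most a constant times $|\phi|_0^4\,Q^{e/2}$.

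Outside a set of finite measure $\langle Q\rangle\leq\varrho^3$. By concavity of the logarithm and \eqref{eq:git},
\[ T_g\leq\langle\log\|g\|\rangle+O(1)\leq6T_\Sigma+\frac e2\log\langle Q\rangle+O(1)\leq6T_\Sigma+O(\log\varrho).\qedhere \]
\end{proof}

\section{Proof of the classification}\label{sec:end}

\begin{lem}\label{lem:count}
Let $X$ be general. Over any algebraically closed extension of $\CC$, every small curve is a rational normal curve of degree $e\leq(n-4)/\delta$, and meets only finitely many other small curves.
\end{lem}

\begin{proof}
Consider connected reduced curves of degree $e\leq2d^{1/3}$ in $\PP^n$ which span a $\rho$-plane; necessarily $\rho\leq e$. They form a family of dimension at most $(\rho+1)(n-\rho)+4e^2$. Indeed, within its span such a curve is determined by a birational image in a plane together with at most $e$ sections of $\OO(1)$ on its normalisation, and $h^0(\OO(1))\leq2e$ there. The plane image also shows that the curve imposes at least $ed-e^2$ conditions on forms of degree $d$. So if a general $X$ contains one then
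\[ (\rho+1)n+5e^2\geq ed . \]
As $e=o(\delta)$, this forces $\rho=e$ and $e\leq2n/\delta\leq d^{1/3}$. By specialisation the same holds for curves in $X$ over any extension of $\CC$.

An integral curve with $\rho=e$ is a rational normal curve. These depend on $(n+1)(e+1)-4$ parameters and impose $ed+1$ conditions, which gives $e\delta\leq n-4$. If infinitely many small curves met a given one, adding them one at a time would produce a connected curve with degree in $(d^{1/3},2d^{1/3}]$, which we have excluded.
\end{proof}

\begin{propn}\label{prop:constant}
Let $X$ be general. Every small curve $\Sigma$ over $\mc M$ which has an $\mc M$-point is defined over $\CC$.
\end{propn}

\begin{proof}
Suppose that the Chow point of $\Sigma$ is not constant. After composing with the exponential we may assume that it is transcendental. By Lemma \ref{lem:count}, $\Sigma$ is a rational normal curve, and it is isomorphic to $\PP^1_{\mc M}$ because it has a point. Only finitely many points of $\Sigma(\overline{\mc M})$ lie on other small curves. By Theorem \ref{thm:tsen} there is an $\mc M$-point $g$, different from these, with $T_g\leq6T_\Sigma+O(\log\varrho)$ outside a set of finite measure.

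Now $\Sigma$ is the only small curve over $\overline{\mc M}$ through $g$. So it is defined over the field generated by the coordinates of $g$, and in particular $g$ is transcendental. The curve which Theorem \ref{thm:structure} attaches to $g$ must be $\Sigma$. Hence
\[ \frac16\leq\lim\frac{T_\Sigma}{T_g}\leq\frac1d, \]
a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f$ be an entire curve in $X$. Composing with the exponential makes it transcendental without changing its Zariski closure. By Theorem \ref{thm:structure} it is a point of a small curve over $\mc M$. By Proposition \ref{prop:constant} this curve is defined over $\CC$, and Lemma \ref{lem:count} identifies it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
A rational curve is the image of an entire curve. Those in Theorem \ref{thm:main} have bounded degree and $X$ is not uniruled, which gives (i). For (ii), restrict the map to the lines through the origin. Its image then lies in the union of the small curves through one point. There are finitely many of these by Lemma \ref{lem:count}, so the image lies in one of them. An entire curve in the variety of lines would be a non-constant line over $\mc M$, which Proposition \ref{prop:constant} excludes. Since a compact complex space without entire curves is Kobayashi hyperbolic \cite{Brody}, this gives (iii). Finally $(n-4)/\delta<1$ when $d\geq2n-2$, which gives (iv).
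\end{proof}

\end{document}
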